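# Berger's holonomy theorem for connections with closed skew torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the irreducible holonomy algebras of metric connections whose torsion is a closed 3-form. On compact manifolds they are exactly the Riemannian holonomy algebras. On complete manifolds there is exactly one more family, $\mathfrak{sp}(m)\oplus\mathfrak u(1)$. Without completeness every subalgebra of $\mathfrak{so}(n)$ occurs, but the geometries with any other irreducible holonomy are locally explicit double quotients of Lie groups. We also construct compact inhomogeneous nearly integrable geometries in dimensions 5, 8, 14 and 26.

## 1. Introduction

A 3-form $T$ on a connected Riemannian manifold $(M^n,g)$ defines the metric connection $\nabla=\nabla^g+\frac12T$ with torsion $T$. We call $(M,g,T)$ a *closed torsion geometry* if $dT=0$. Its *holonomy algebra* is that of $\nabla$.

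Godliński and Nurowski [GN] studied geometries in which a connection with skew torsion preserves Cartan's cubic form $\Upsilon$. They called these *nearly integrable*, and used fifth order ODEs to obtain inhomogeneous examples in conformal signature $(3,2)$. The Riemannian versions live in dimensions 5, 8, 14, 26 [BN, Nu], and the examples in [BN, CF, ABF, AFH] are homogeneous. Behind this work lies a general question: which holonomy groups can a connection with skew torsion have, and how rigid is the geometry?

**Known results.**

- For $T=0$, the theorem of Berger and Simons [Be, Si] gives the irreducible *Riemannian holonomy algebras*. They are $\mathfrak{so}(n)$, $\mathfrak u(m)$, $\mathfrak{su}(m)$, $\mathfrak{sp}(m)$, $\mathfrak{sp}(m)\oplus\mathfrak{sp}(1)$, $\mathfrak g_2$, $\mathfrak{spin}(7)$, and the isotropy algebras of irreducible symmetric spaces. If the holonomy is irreducible and not transitive on the sphere, the metric is locally symmetric.
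- Cartan and Schouten classified flat connections with skew torsion.
- For $\nabla T=0$ the irreducible case was classified by Cleyton and Swann [CS] and completed by Moroianu and Schwahn [MS1]. See also [MS2, Ni].
- The skew-torsion holonomy theorem [OR, Na, Re] concerns the algebra generated by the forms $\iota_XT$, which in general is not the holonomy algebra.
- For closed torsion, Stecker [St] proved a submersion theorem in the reducible case.

A Berger-type theorem for skew torsion is described as open in [CPR]. We prove one for closed torsion, with no assumption on $\nabla T$.

**Theorem A.** Let $\mathfrak h\subset\mathfrak{so}(n)$, $n\ge2$, be a subalgebra.

1. If $\mathfrak h$ is irreducible, it is the holonomy algebra of a compact closed torsion geometry if and only if it is a Riemannian holonomy algebra.
2. If $\mathfrak h$ is irreducible, it is the holonomy algebra of a complete closed torsion geometry if and only if it is a Riemannian holonomy algebra or $\mathfrak{sp}(m)\oplus\mathfrak u(1)\subset\mathfrak{so}(4m)$, $m\geq 2$.
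3. Every $\mathfrak h$, irreducible or not, is the holonomy algebra of a closed torsion geometry on an $n$-ball.

Call an irreducible $\mathfrak h$ *exotic* if it is not listed in A(2). Put $V=\mathbb R^n$ and $k=\dim\mathfrak h$, and write $\mathfrak S$ for a cyclic sum. Define
$$\partial:\operatorname{Hom}(V,\mathfrak h)\to\Lambda^3V^*,\qquad \partial a(x,y,z)=\mathfrak S\,\langle a(x)y,z\rangle,\qquad \mathcal P(\mathfrak h)=\ker\partial .$$

**Theorem B.** Let $(M,g,T)$ be a closed torsion geometry with holonomy algebra $\mathfrak h$.

1. If $\mathcal P(\mathfrak h)=0$, then $(M,g,T)$ is locally a double quotient $L\backslash D/H$ as in Section 3. Here $D$ is a Lie group with a bi-invariant metric of signature $(n+k,k)$, and $H,L$ are null subgroups of dimension $k$.
2. If $\mathfrak h$ is exotic, then $\mathcal P(\mathfrak h)=0$, and the Lie algebras $(\mathfrak d,\mathfrak h,\mathfrak l)$ are of one of two types.
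   - (i) $\mathfrak d=\mathfrak h\ltimes(V\oplus\mathfrak h^*)$ is the algebra (3.2), and $\mathfrak l$ is conjugate to $\mathfrak h$.
   - (ii) $\mathfrak d=\mathfrak g\oplus\mathfrak h$ with form $B\oplus(-\iota^*B)$. Here $\mathfrak g$ is compact simple with invariant inner product $B$, and $\iota:\mathfrak h\to\mathfrak g$ is a non-symmetric isotropy irreducible embedding. The two null subalgebras are the graphs of $\iota$ and of a homomorphism $\varphi:\mathfrak h\to\mathfrak g$ with $\varphi^*B=\iota^*B$.

For $\mathfrak h=0$, B(1) is the Cartan–Schouten theorem for closed torsion.

Although Berger's list survives on compact manifolds, the conclusion "locally symmetric" fails for every non-transitive entry.

**Theorem C.** Let $(M,g)$ be a simply connected compact irreducible symmetric space of rank at least 2. There is a deformation $(g_t,T_t)$ of $(g,0)$, with $T_t$ exact, which for small $t\ne0$ has the same holonomy algebra and is not locally homogeneous. On $SU(3)/SO(3)$, $SU(3)$, $SU(6)/Sp(3)$ and $E_6/F_4$ it gives nearly integrable structures $(g_t,\Upsilon_t)$ that are not locally homogeneous.

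Closedness is necessary in A(1) and A(2): the canonical connection of the Berger space $SO(5)/SO(3)$ has skew torsion and exotic holonomy. We do not treat the global problem for non-closed torsion. Nor do we classify the geometries whose holonomy is a Riemannian holonomy algebra.

## 2. Preliminaries

We identify a skew endomorphism $A$ with the 2-form $\langle A\cdot,\cdot\rangle$. We write $R(x,y,z,w)=\langle R(x,y)z,w\rangle$ for the curvature of $\nabla$, and $(e_i)$ for an orthonormal basis. Set $\sigma=\frac12\sum\iota_{e_i}T\wedge\iota_{e_i}T$. The formula for $d$ in terms of $\nabla$ and the first Bianchi identity read
$$dT=\sum e^i\wedge\nabla_{e_i}T+2\sigma,\tag{2.1}$$
$$b(x,y,z;w):=\mathfrak S_{xyz}R(x,y,z,w)=\mathfrak S_{xyz}(\nabla_xT)(y,z,w)+\sigma(x,y,z,w).$$

Write $T=\tau+\partial a$ with $\tau\perp\operatorname{im}\partial$ and $a\perp\mathcal P(\mathfrak h)$. Thus $a$ is a 1-form with values in the bundle of holonomy algebras.

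**Lemma 1.** If $dT=0$, then $\nabla\tau=0$ and $\nabla_wa-R(w,\cdot)\in\mathcal P(\mathfrak h)$ for all $w$.

*Proof.* Put $N=(\nabla_wT)(x,y,z)$ and abbreviate $\sigma(x,y,z,w)$ to $\sigma$. By (2.1), $\mathfrak S_{xyz}(\nabla_xT)(y,z,w)=N-2\sigma$. Hence $b(x,y,z;w)=N-\sigma$. The skew symmetries of $R$ then give the known identity
$$2\,\mathfrak S_{xyz}R(w,x,y,z)=b(x,y,z;w)+\mathfrak S_{xyz}b(w,x,y;z)=(N-\sigma)+(N-2\sigma+3\sigma)=2N.$$
Thus $\nabla_wT=\partial(R(w,\cdot))$. Since $\partial$ is parallel, both claims follow. ∎

The space $\mathcal P(\mathfrak h)$ is the generalized first prolongation of [CD]. It also arises in Lorentzian holonomy theory, where it has been computed.

**Theorem LG** (Leistner [Le]; Galaev [Ga, Table 1 and proof of Theorem 1]). If $\mathfrak h$ is exotic, then $\mathcal P(\mathfrak h)=0$. For $m\ge2$ we have $\mathcal P(\mathfrak{sp}(m)\oplus\mathfrak u(1))=\mathcal P(\mathfrak{sp}(m))$, and each element $p$ of this space satisfies $\sum p(e_i)e_i=0$.

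On a manifold with a closed 3-form $T$, consider sums $s=Y+\eta$ of a vector field and a 1-form. Their pairing and Dorfman bracket are
$$\langle s,s'\rangle=\tfrac12(\eta(Y')+\eta'(Y)),\qquad [s,s']=[Y,Y']+\mathcal L_Y\eta'-\iota_{Y'}d\eta+T(Y,Y',\cdot).$$
We use three standard facts. The operator $[s,\cdot]$ is a derivation of the bracket and of the pairing. We have $[s,s]=d\langle s,s\rangle$. Finally, with $X^\pm=X\pm g(X,\cdot)$, Koszul's formula gives Hitchin's formula [Hi]
$$g(\nabla_XY,Z)=\langle[X^-,Y^+],Z^+\rangle.\tag{2.2}$$

## 3. Double quotients and proof of A(3)

The spaces in this section are the targets of the null-gauged WZW models of string theory [KT]. We prove the properties we need.

Let $\mathfrak d$ be a Lie algebra with an invariant form of signature $(n+k,k)$. Let $\mathfrak h,\mathfrak l$ be isotropic subalgebras of dimension $k$ with $\mathfrak h\cap\mathfrak l=0$. Then $V=\mathfrak h^\perp/\mathfrak h$ is Euclidean, and we assume that $\mathfrak h$ acts faithfully on it. The null vectors of $\mathfrak h^\perp$ lie in $\mathfrak h$, so $\mathfrak h$ and $\mathfrak l$ pair nondegenerately.

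Work near the identity of a group $D$ with Lie algebra $\mathfrak d$, and trivialise $TD$ by left translations. Let $L$ act on the left and $H$ on the right. The orbit through $\gamma$ has tangent space $\mathfrak h\oplus\mathfrak l_\gamma$, where $\mathfrak l_\gamma=\operatorname{Ad}_\gamma^{-1}\mathfrak l$. Thus
$$\mathfrak d=\mathfrak h\oplus\mathfrak l_\gamma\oplus\mathcal H_\gamma,\qquad \mathcal H_\gamma=\mathfrak h^\perp\cap\mathfrak l_\gamma^\perp,\tag{3.1}$$
and $\mathcal H_\gamma$ is positive definite. So the local quotient $M=L\backslash D/H$ is a Riemannian $n$-manifold.

Lift vector fields on $M$ to invariant sections $X,Y,Z,\dots$ of $\mathcal H$. Let $x,y,z,\dots$ be the corresponding $\mathfrak d$-valued functions. Define $\nabla_XY=\operatorname{pr}_{\mathcal H}(Xy)$. This descends to a metric connection on $M$, because the flat connection $Xy$ on $D$ is bi-invariant and metric.

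**Proposition 2.** The torsion of $\nabla$ is the closed 3-form $T(X,Y,Z)=-\langle[x,y],z\rangle$. If $\mathfrak l^\perp$ generates $\mathfrak d$, the holonomy algebra is $\mathfrak h\subset\mathfrak{so}(V)$.

*Proof.* The field $[X,Y]$ corresponds to $Xy-Yx+[x,y]$. This gives the formula for $T$.

Let subscripts denote components in (3.1). Differentiating $y\in\mathfrak h^\perp$ gives $(Xy)_{\mathfrak l}=0$. Differentiating $\operatorname{Ad}_\gamma y\in\mathfrak l^\perp$ gives $(Xy)_{\mathfrak h}=-[x,y]_{\mathfrak h}$. So the vertical part of $[X,Y]$ is $[x,y]_{\mathfrak l}-[x,y]_{\mathfrak h}$.

The form $\langle[\cdot,\cdot],\cdot\rangle$ is closed on $D$. Hence $dT(X,Y,Z,W)$ is a multiple of the total alternation of
$$\langle[x,y]_{\mathfrak l},[z,w]_{\mathfrak h}\rangle-\langle[x,y]_{\mathfrak h},[z,w]_{\mathfrak l}\rangle .$$
This expression changes sign when the two pairs are exchanged, which is an even permutation. So $dT=0$.

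The isometries $\mathcal H_\gamma\to\mathfrak h^\perp/\mathfrak h$ identify $L\backslash D$ locally with an $H$-reduction of the frame bundle of $M$. We have $\nabla_XY\equiv Xy \pmod{\mathfrak h}$. So $\nabla$ preserves this reduction, and its horizontal distribution is the image $\mathfrak l_\gamma^\perp/\mathfrak l_\gamma$ of $\mathcal H_\gamma$. The preimage of this distribution in $D$ is spanned by the right-invariant fields from $\mathfrak l^\perp$. If $\mathfrak l^\perp$ generates $\mathfrak d$, the distribution is therefore bracket generating, and the holonomy algebra is all of $\mathfrak h$. ∎

*Proof of A(3).* Given $\mathfrak h\subset\mathfrak{so}(V)$, form the double extension in the sense of Medina and Revoy:
$$\mathfrak d=\mathfrak h\ltimes\mathfrak n,\qquad \mathfrak n=V\oplus\mathfrak h^*,\qquad [v,w](A)=\langle Av,w\rangle .\tag{3.2}$$
Here $[V,V]\subset\mathfrak h^*$, and $\mathfrak h^*$ is central in $\mathfrak n$. The metric of $V$ and the pairing of $\mathfrak h$ with $\mathfrak h^*$ define an invariant form. Since $[V,V]=\mathfrak h^*$, the space $\mathfrak h^\perp=\mathfrak h\oplus V$ generates $\mathfrak d$.

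Choose a regular $\alpha\in\mathfrak h^*$. Its stabiliser $\mathfrak t$ is abelian and acts faithfully on $V$ by skew maps. So some $v\in V$ has trivial stabiliser in $\mathfrak t$. Put $\kappa=\exp\operatorname{ad}(v+\alpha)$ and $\mathfrak l=\kappa\mathfrak h$.

Suppose $A$ and $\kappa A$ both lie in $\mathfrak h$. Reducing modulo $\mathfrak n$ gives $\kappa A=A$. As $\operatorname{ad}(v+\alpha)$ is nilpotent, $[A,v+\alpha]=0$, so $A=0$. Thus $\mathfrak h\cap\mathfrak l=0$. Also $\mathfrak l^\perp=\kappa\mathfrak h^\perp$ generates $\mathfrak d$, so Proposition 2 applies. ∎

## 4. Proof of B(1)

Assume $\mathcal P(\mathfrak h)=0$ and pass to the universal cover. Let $P\to M$ be the holonomy bundle, with connected group $H$, solder form $\theta$ and connection form $\omega$. Any two points of $P$ are joined by a horizontal curve. The standard horizontal fields $B_x$ and the fundamental fields $A^*$ satisfy
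$$[B_x,B_y]=-B_{T(x,y)}-R(x,y)^*,\qquad[A^*,B_x]=B_{Ax}.$$

We construct $\mathfrak d$ inside the sections of $TP\oplus T^*P$, with the bracket twisted by the pullback of $T$. The enlargement of $V$ by $\mathfrak h\oplus\mathfrak h^*$ below resembles the Poláček–Siegel construction; see [HHO].

Let $G=\langle\theta,\theta\rangle$ and $W=\{X-G(X,\cdot):X\text{ horizontal}\}$. A section $s=Y+\eta$ of $W^\perp$ has the form
$$Y=B_v+A^*,\qquad\eta=\langle v,\theta\rangle+2\alpha(\omega),$$
where $(v,A,\alpha):P\to V\oplus\mathfrak h\oplus\mathfrak h^*$ is a function. The pairing is
$$\langle s,s'\rangle=\langle v,v'\rangle+\alpha(A')+\alpha'(A),$$
of signature $(n+k,k)$. Define
$$\mathfrak d=\{s\in\Gamma(W^\perp):[s,\Gamma(W)]\subset\Gamma(W)\}.$$

**Step 1. A section $s$ lies in $\mathfrak d$ if and only if, for all $x,z\in V$ and $X=B_x$,**
$$XA=R(x,v),\qquad\langle Xv,z\rangle=-\alpha(R(x,z)),\qquad X\alpha=0.\tag{4.1}$$

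The defining condition says that $[Y,X]$ is horizontal and that
$$(\mathcal L_YG)(X,\cdot)+d\eta(X,\cdot)=T(Y,X,\cdot).\tag{4.2}$$
We have
$$\omega([X,Y])=XA-R(x,v),\qquad \theta([X,Y])=Xv-T(x,v)-Ax.$$
So horizontality is the first equation of (4.1). For $Z=B_z$,
$$(\mathcal L_YG)(X,Z)=\langle Xv,z\rangle+\langle Zv,x\rangle,$$
$$d\eta(X,Z)=\langle Xv,z\rangle-\langle Zv,x\rangle+T(x,z,v)+2\alpha(R(x,z)).$$
So (4.2) evaluated on $Z$ is the second equation. For $C\in\mathfrak h$,
$$(\mathcal L_YG)(X,C^*)=\langle x,C^*v+Cv\rangle,$$
$$d\eta(X,C^*)=2(X\alpha)(C)-\langle C^*v,x\rangle+\langle v,Cx\rangle,$$
where $C^*v$ is the derivative of $v$. So (4.2) evaluated on $C^*$ is the third equation.

**Step 2. $\mathfrak d$ is a finite-dimensional Lie algebra with an invariant form.**

The system (4.1) is a linear ODE along each horizontal curve, and it preserves the pairing. Hence evaluation $\mathfrak d\to W_p^\perp$ is injective for every $p$, and $\langle s,s'\rangle$ is constant on $P$ for $s,s'\in\mathfrak d$.

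For $s\in\mathfrak d$, the derivation $[s,\cdot]$ preserves $\Gamma(W)$, hence also $\Gamma(W^\perp)$. The Leibniz identity then shows that $\mathfrak d$ is closed under the bracket. The bracket is skew on $\mathfrak d$, since $[s,s]=d\langle s,s\rangle=0$. The form is invariant because it is constant.

**Step 3. Evaluation $\mathfrak d\to W_p^\perp$ is onto.**

The constant triples $(0,A,0)$ solve (4.1). They form an isotropic subalgebra, which we identify with $\mathfrak h$.

Since $\mathcal P(\mathfrak h)=0$, Lemma 1 gives $(\nabla_xa)(v)=R(x,v)$. So $s_v=(v,a(v),0)$ solves (4.1) for each constant $v\in V$. Equivariance of $a$ gives $[A,s_v]=s_{Av}$. Therefore
$$\langle[s_v,s_w],A\rangle=\langle[A,s_v],s_w\rangle=\langle Av,w\rangle.\tag{4.3}$$
As $\mathfrak h$ acts faithfully on $V$, the $\alpha$-components of the brackets $[s_v,s_w]$ span $\mathfrak h^*$. This proves surjectivity. Identifying $v$ with $s_v$, we have $\mathfrak h^\perp=\mathfrak h\oplus V$.

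**Step 4. Identification with a double quotient.**

The homomorphism $s\mapsto Y$ is a transitive infinitesimal right action of $\mathfrak d$ on $P$. It extends the principal action of $\mathfrak h$. The stabiliser of $p$ is
$$\mathfrak l_p=\{s:v(p)=0,\ A(p)=0\}.$$
It is isotropic of dimension $k$, and
$$\mathfrak l_p\cap\mathfrak h=0\quad\text{for every }p\in P.\tag{4.4}$$
Moreover $s\in\mathfrak l_p^\perp$ exactly when $Y(p)$ is horizontal, and then $|Y(p)|^2=\langle s,s\rangle$. For $s\in\mathfrak h^\perp\cap\mathfrak l_p^\perp$, the vector $\theta(Y(p))$ is the class of $s$ in $\mathfrak h^\perp/\mathfrak h=V$.

Fix $p$ and put $\mathfrak l=\mathfrak l_p$. By Lie's theorem, $P$ is equivariantly isomorphic near $p$ to $L\backslash D$. We have just seen that its horizontal distribution and solder form are those of Proposition 2. Hence so are $g$ and $\nabla$. This proves B(1). ∎

We will also need that **$\mathfrak l^\perp$ generates $\mathfrak d$**. By local homogeneity, the iterated brackets of horizontal fields span an involutive distribution of constant rank. Horizontal curves stay in its leaves, so this distribution is $TP$. This is the claim.

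## 5. Proof of B(2)

Let $\mathfrak h$ be exotic, so $n\ge3$. By Theorem LG, Section 4 applies. The group $H$ is compact, being connected and irreducible. It acts on $\mathfrak d$ and integrates $\operatorname{ad}\mathfrak h$. Thus $\mathfrak d\cong\mathfrak h\oplus V\oplus\mathfrak h^*$ as a module.

The module $V$ does not occur in $\mathfrak h\cong\mathfrak h^*$. Otherwise faithfulness would make it the adjoint module of a simple algebra, which is not exotic. So every ideal of $\mathfrak d$ either contains $V$ or is orthogonal to $V$.

If $\mathfrak i\perp V$ is an ideal, then $\mathfrak i\cap\mathfrak h^\perp\subset\mathfrak h$ and $[\mathfrak i\cap\mathfrak h,V]\subset\mathfrak i\cap V=0$. Hence
$$\mathfrak i\perp V\ \Longrightarrow\ \mathfrak i\cap\mathfrak h^\perp=0.\tag{5.1}$$
Recall also that, for any ideal $\mathfrak i$, the space $\mathfrak i^\perp$ is an ideal commuting with $\mathfrak i$. Let $\mathfrak n$ be the nilradical of $\mathfrak d$ and $\mathfrak r$ its radical.

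**Case 1: $V\subset\mathfrak n$.** A nilpotent skew endomorphism vanishes, so $\mathfrak n\cap\mathfrak h=0$. By (4.3), $\dim(V+[V,V])\ge n+k$. Hence $\mathfrak d=\mathfrak h\ltimes\mathfrak n$.

Let $A+x\in\mathfrak n^\perp$, with $A\in\mathfrak h$ and $x\in\mathfrak n$. On $\mathfrak n$ the map $\operatorname{ad}A=-\operatorname{ad}x$ is nilpotent, so $A=0$. Thus $\mathfrak n^\perp\cong\mathfrak h^*$ is central in $\mathfrak n$, and $\mathfrak n=V\oplus\mathfrak n^\perp$. The nilpotent algebra $\mathfrak n/\mathfrak n^\perp$ has a definite invariant form, so it is abelian. By (4.3), $\mathfrak d$ is the algebra (3.2).

Let $\mathfrak l'$ be the projection of $\mathfrak l$ to $\mathfrak h$. As $\mathfrak l$ is isotropic, $\mathfrak l\cap\mathfrak n$ lies in $\mathfrak h^*$ and annihilates $\mathfrak l'$. By dimension it is the full annihilator of $\mathfrak l'$. So $\mathfrak l^\perp$ lies in the subalgebra $\mathfrak l'\ltimes\mathfrak n$. Since $\mathfrak l^\perp$ generates $\mathfrak d$, we get $\mathfrak l'=\mathfrak h$, and $\mathfrak l$ is a complement to $\mathfrak n$.

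By the Levi–Malcev theorem we may conjugate $\mathfrak l$ so that $[\mathfrak l,\mathfrak l]=[\mathfrak h,\mathfrak h]$. The centre of $\mathfrak h$ is zero or a line $\mathbb RJ$. In the second case the centre of $\mathfrak l$ is spanned by a null element $J+v+\alpha$ commuting with $[\mathfrak h,\mathfrak h]$. Since $n\geq3$, the algebra $[\mathfrak h,\mathfrak h]$ is nonzero, and it has no fixed vector in $V$. So $v=0$ and $\alpha$ kills $[\mathfrak h,\mathfrak h]$. Nullity gives $\alpha(J)=0$. Thus $\mathfrak l=\mathfrak h$, and we have type (i).

**Case 2: $V\perp\mathfrak n$.** Then $V\perp\mathfrak r$, since otherwise $V=[\mathfrak h,V]\subset[\mathfrak d,\mathfrak r]\subset\mathfrak n$. The radical $\mathfrak r\cap\mathfrak r^\perp$ of $\mathfrak r^\perp$ is central in $\mathfrak r^\perp$. So $\mathfrak r^\perp$ is the sum of this radical and of simple ideals of $\mathfrak d$. As $V\subset\mathfrak r^\perp$, one of these simple ideals, say $\mathfrak g$, contains $V$. It is nondegenerate, so $\mathfrak d=\mathfrak g\oplus\mathfrak s$ with $\mathfrak s=\mathfrak g^\perp$.

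By (5.1), $\mathfrak s\cap\mathfrak h^\perp=0$. Hence the projection $\iota:\mathfrak h\to\mathfrak g$ is injective, and the projection $\mathfrak h\to\mathfrak s$ is onto.

Since $H$ is compact, $\iota(\mathfrak h)$ lies in the compact part $\mathfrak c$ of a Cartan decomposition of $\mathfrak g$. On $\mathfrak c$ our form is a multiple of the Killing form of $\mathfrak g$. Suppose the multiple were zero. Then $\mathfrak g$ would be a complex simple algebra with a form of split signature. Also $\mathfrak s$ would be isotropic, hence zero. This contradicts $n>0$.

So the form is definite on $\mathfrak c$, and the isotropic kernel $\mathfrak h\cap\mathfrak g$ of $\mathfrak h\to\mathfrak s$ is zero. Thus $\mathfrak s\cong\mathfrak h$ and $\mathfrak g=\iota(\mathfrak h)\oplus V$. By irreducibility, $\mathfrak c$ is $\iota(\mathfrak h)$ or $\mathfrak g$. The pair $(\mathfrak g,\iota(\mathfrak h))$ is not symmetric, since $\mathfrak h$ is exotic. So $\mathfrak g=\mathfrak c$ is compact, with positive definite form $B$.

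Finally, $\mathfrak l$ is isotropic, so it meets $\mathfrak g$ trivially. It is therefore the graph of a homomorphism $\varphi$ with $\varphi^*B=\iota^*B$. This is type (ii). ∎

## 6. Exotic holonomy forces incompleteness

We quote the following classification results. Let $(\mathfrak g,\mathfrak h)$ be a non-symmetric isotropy irreducible pair with $\mathfrak g$ compact simple. By Wolf's classification [Wo], $\mathfrak h$ is semisimple.

- **(W1)** If $\mathfrak g$ is exceptional, then $\mathfrak h$ has a simple ideal of Dynkin index 1, or the pair is one of
$$\mathfrak{su}(2)\subset\mathfrak g_2,\quad\mathfrak g_2\subset\mathfrak e_6,\quad\mathfrak{su}(3)\subset\mathfrak e_6,\quad\mathfrak{su}(3)\subset\mathfrak e_7,$$
with indices 28, 3, 9, 21 respectively [Wo, Dy]. In each of these cases, and for index 1 in any simple $\mathfrak g$, there is only one inner conjugacy class of $\mathfrak{su}(2)\subset\mathfrak g$ of that index [Dy].
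- **(W2)** Let $\mathfrak g=\mathfrak{so}(N)$, $\mathfrak{su}(N)$ or $\mathfrak{sp}(N)$ act on $U=\mathbb R^N$, $\mathbb C^N$ or $\mathbb H^N$, with skew commutant $\mathfrak z=0$, $\mathfrak u(1)$ or $\mathfrak{sp}(1)$. Unless the pair is $\mathfrak g_2\subset\mathfrak{so}(7)$, the action of $\mathfrak h\oplus\mathfrak z$ on $U$ is the isotropy representation of a compact irreducible symmetric space. This is Wall's observation; see [Wo, WZ]. The only non-simple $\mathfrak h$ in $\mathfrak{so}(N)$ is $\mathfrak{sp}(m)\oplus\mathfrak{sp}(1)\subset\mathfrak{so}(4m)$, where $\mathfrak{sp}(m)$ has index 1.
- **(W3)** By Cartan's list, a compact irreducible symmetric pair is determined by the dimension of the space and the isomorphism type of the isotropy algebra.

**Lemma 3.** In type (ii) of Theorem B, there is a nonzero $A\in\mathfrak h$ such that $\iota(A)$ and $\varphi(A)$ are conjugate in $\mathfrak g$.

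*Proof.* The restrictions of $\iota$ and $\varphi$ to any $\mathfrak{su}(2)\subset\mathfrak h$ have the same index. A long-root $\mathfrak{su}(2)$ of a simple ideal has the same index in $\mathfrak g$ as that ideal. So (W1) settles exceptional $\mathfrak g$, and also $\mathfrak{sp}(m)\oplus\mathfrak{sp}(1)\subset\mathfrak{so}(4m)$. The pair $\mathfrak g_2\subset\mathfrak{so}(7)$ does not have exotic isotropy.

In the remaining cases put $\mathfrak k=\mathfrak h\oplus\mathfrak z$. Let $U$ and $U'$ be the real orthogonal $\mathfrak k$-modules defined by $\iota$ and $\varphi$. They are faithful and have the same dimension and the same trace form.

Let $(A_i)$ be an orthonormal basis of $\mathfrak k$ for an invariant inner product. On an orthogonal module, the bracket $[x,y]=\sum\langle A_ix,y\rangle A_i$ defines a compact symmetric pair exactly when the 4-form $Q=\sum A_i\wedge A_i$ vanishes. This is the Jacobi identity, a criterion due to Cartan and Kostant. By (W2) we can choose the inner product so that $Q=0$ on $U$.

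For skew endomorphisms $A,A'$,
$$\langle A\wedge A,A'\wedge A'\rangle=\tfrac12(\operatorname{tr}AA')^2-\operatorname{tr}(AA'AA').$$
With $C=\sum A_i^2$, this gives
$$|Q|^2=\tfrac12\sum_{i,j}(\operatorname{tr}A_iA_j)^2-\tfrac12\sum_{i,j}\operatorname{tr}\big([A_i,A_j]^2\big)-\operatorname{tr}(C^2).$$
The two sums and $\operatorname{tr}C$ depend only on the trace form. On $U$ the symmetric operator $C$ is a nonzero scalar, so it minimises $\operatorname{tr}(C^2)$ for the given trace. Hence $|Q|^2\le0$ on $U'$. So $Q=0$ on $U'$, and $C$ is a nonzero scalar there too.

Thus $U'$ is the isotropy module of a compact symmetric pair without Euclidean factor. This pair is irreducible. Indeed, in a product pair each simple ideal of $\mathfrak k$, and also a one-dimensional centre, acts on only one factor. Here either $\mathfrak k$ is simple, or $\mathfrak z$ acts without fixed vectors. By (W3), $U'$ is the twist of $U$ by an automorphism of $\mathfrak k$.

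Automorphisms preserve the conjugacy class of the principal $\mathfrak{su}(2)\subset[\mathfrak k,\mathfrak k]$. So this subalgebra has the same character on $U$ and $U'$. That character is the product of two factors. The first is the character of the principal $\mathfrak{su}(2)\subset\mathfrak h$ on the defining complex module of $\mathfrak g$. The second is $1$, $2$ or $t+t^{-1}$, according to $\mathfrak z$. Cancelling it, we find that $\iota(A)$ and $\varphi(A)$ have the same eigenvalues for $A$ in the principal $\mathfrak{su}(2)\subset\mathfrak h$.

This proves conjugacy in $SU(N)$, $Sp(N)$ or $O(N)$. In the last case $U\otimes\mathbb C$ is irreducible and orthogonal, so the principal $\mathfrak{su}(2)$ acts with integer spins. Then $\iota(A)$ has a kernel, and the conjugation can be made in $SO(N)$. ∎

**Proposition 4.** A closed torsion geometry with exotic holonomy is incomplete.

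*Proof.* Suppose it is complete, and use the notation of Section 4. Let $q\in P$ and $s\in\mathfrak l_q^\perp$. Let $c(t)$ be the integral curve through $q$ of the vector field of $s$. Then
$$\mathfrak l_{c(t)}=\exp(-t\operatorname{ad}s)\,\mathfrak l_q.$$
So $s\in\mathfrak l_{c(t)}^\perp$ for all $t$. Hence $c$ is horizontal, of constant speed $\langle s,s\rangle^{1/2}$. As $M$ is complete and $H$ is compact, $c$ is defined for all time.

Now suppose $\kappa\in\operatorname{Int}(\mathfrak d)$ and $\kappa\mathfrak l=\mathfrak l_q$ for some $q$. For $s\in\mathfrak l^\perp$, apply the above to $\kappa s\in\mathfrak l_q^\perp$. It shows that $\kappa\exp(\operatorname{ad}s)\mathfrak l$ is again the stabiliser of a point of $P$. Since $\mathfrak l^\perp$ generates $\mathfrak d$, these exponentials generate $\operatorname{Int}(\mathfrak d)$. So every conjugate of $\mathfrak l$ is a stabiliser.

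By (4.4), no conjugate of $\mathfrak l$ meets $\mathfrak h$ nontrivially. This is false in type (i), and false in type (ii) by Lemma 3. ∎

This proves necessity in A(2).

## 7. Proof of A(1)

Every irreducible Riemannian holonomy algebra occurs on a compact manifold with $T=0$. Examples are the compact symmetric spaces and the manifolds of Yau, Beauville and Joyce; see [Jo]. By Proposition 4, it remains to exclude $\mathfrak h=\mathfrak{sp}(m)\oplus\mathbb RJ$, $m\ge2$, on a compact $M$.

Put $\operatorname{Ric}(w)=\sum R(w,e_i)e_i$. We use the theorem that compact steady generalized Ricci solitons are gradient ([OSW], [GFS, Chapter 6]):

> If $M$ is compact, $dT=0$, and $\operatorname{Ric}=\nabla u$ for a vector field $u$, then $\operatorname{Ric}=-\nabla\operatorname{grad}f$ for some function $f$.

Since $-1\in Sp(m)$, there is no nonzero parallel 3-form. Lemma 1 therefore gives $T=\partial a$. Locally write $a=\sum_{j\ge0}\alpha_j\otimes A_j$, where $A_0=J$ and the other $A_j$ span $\mathfrak{sp}(m)$. Put
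$$\xi=\alpha_0^\sharp,\qquad u=\sum_i a(e_i)e_i=\sum_jA_j\alpha_j^\sharp .$$
The tensors $J$ and $\xi$ are defined up to a common sign. So $u$, $J\xi$ and $|\xi|^2$ are globally defined.

By Lemma 1 and Theorem LG, the $J$-component of $R$ is $\nabla\alpha_0$, and $\operatorname{Ric}=\nabla u$. By the soliton theorem, $u+\operatorname{grad}f$ is parallel for some $f$. Irreducibility gives $u=-\operatorname{grad}f$.

Now we compute (2.1) modulo the parallel ideal $I\subset\Lambda^*T^*M$ generated by $\mathfrak{sp}(m)$. We have $\nabla T\equiv\nabla\alpha_0\wedge J$ and
$$\iota_{e_i}T\equiv\alpha_0(e_i)J-\sum_j\alpha_j\wedge(A_je_i)^\flat .$$
Moreover $\sum_i(A_je_i)^\flat\wedge(A_le_i)^\flat=[A_j,A_l]\in I$. So $dT=0$ gives $J\wedge\psi\in I$, where
$$\psi=\sum_ie^i\wedge\nabla_{e_i}\alpha_0+|\xi|^2J-2\sum_j\alpha_j\wedge(A_j\xi)^\flat .$$

At a point, choose a complex structure $K$ in the quaternionic structure that anticommutes with $J$, and take types with respect to $K$. Elements of $\mathfrak{sp}(m)$ have type $(1,1)$, so $J^{2,0}\wedge\psi^{2,0}=0$. The form $J^{2,0}$ is a nonzero multiple of the invariant complex symplectic form $\Omega$. Since $m\ge2$, we get $\Omega^{m-1}\wedge\psi^{2,0}=0$. This says that $\psi^{2,0}$ is Hermitian-orthogonal to $\Omega$. As $J$ has type $(2,0)+(0,2)$, it follows that
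$$0=\langle\psi,J\rangle=-\operatorname{div}(J\xi)+2m|\xi|^2-2\langle u,J\xi\rangle .$$
Here we used that $\nabla$ and $\nabla^g$ have the same divergence. Therefore
$$\operatorname{div}(e^{-2f}J\xi)=2m\,e^{-2f}|\xi|^2 .$$
Integration gives $\xi=0$. So $R$ takes values in $\mathfrak{sp}(m)$, which contradicts the Ambrose–Singer theorem. ∎

## 8. Deformations: Theorem C and the end of A(2)

We use the "TsT" transformation of Lunin and Maldacena [LM]. Its description by brackets follows the treatment of T-duality in [CG].

Let $Z_1,Z_2$ be commuting Killing fields of $(M,g)$, independent on a dense set. Put
$$\beta X=g(Z_1,X)Z_2-g(Z_2,X)Z_1,\qquad \Phi_\pm=1\pm t\beta.$$
The endomorphism $\beta$ is skew, so $\Phi_\pm$ are invertible. Define
$$g_t=g\big((1-t^2\beta^2)^{-1}\cdot,\cdot\big),\qquad b_t=\frac{-t\,Z_1^\flat\wedge Z_2^\flat}{1+t^2|Z_1\wedge Z_2|^2},\qquad T_t=db_t.$$
Then $\Phi_+:(TM,g)\to(TM,g_t)$ is an isometry. Let $\nabla^t$ be the connection of $(g_t,T_t)$.

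**Lemma 5.** With $\zeta_i=g(Z_i,\Phi_-^{-1}\cdot)$,
$$\Phi_+^{-1}\nabla^t\Phi_+=\nabla^g+t\,(\zeta_1\otimes\nabla^gZ_2-\zeta_2\otimes\nabla^gZ_1).\tag{8.1}$$

*Proof.* By continuity we may work in coordinates with $Z_i=\partial_i$. The untwisted bracket satisfies
$$\langle[s,s'],s''\rangle=\langle Ys',s''\rangle-\langle Y's,s''\rangle+\langle Y''s,s'\rangle,$$
where the vector parts $Y,Y',Y''$ differentiate components.

The map $E(X+\eta)=X+t\beta\eta^\sharp+\eta$ is orthogonal and has constant coefficients. It changes vector parts only by multiples of $Z_1$ and $Z_2$. So it preserves the bracket of sections invariant under $Z_1,Z_2$. The map $F(X+\eta)=X+\eta-\iota_Xb_t$ is orthogonal and takes the untwisted bracket to the $T_t$-twisted one.

The definitions of $g_t$ and $b_t$ say that $FE(X^\pm)=(\Phi_\pm X)^\pm$, where the right side is formed with $g_t$. By (2.2), invariant fields therefore satisfy
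$$\nabla^t_{\Phi_-X}\Phi_+Y=\Phi_+\nabla^g_XY.$$
Substitute $X=\Phi_-X+t\beta X$ on the right, and use $\nabla^g_{Z_i}Y=\nabla^g_YZ_i$. This gives (8.1) on invariant fields. These span the tangent spaces, so (8.1) holds. ∎

By Ambrose–Singer, the holonomy algebra at $t=0$ is spanned by finitely many parallel translates of curvature operators. These depend continuously on $t$. We use this in both proofs below.

*Proof of Theorem C.* Choose infinitesimal transvections $Z_1,Z_2$ at a point $o$, orthonormal there and tangent to a flat. They commute, and they are independent on a dense set by analyticity. On a compact irreducible symmetric space, $\nabla^gZ_i$ takes values in the holonomy algebra $\mathfrak h$. By (8.1), the holonomy algebra of $\nabla^t$ lies in $\mathfrak h$. By continuity it equals $\mathfrak h$ for small $t$.

Since $\nabla^gZ_i(o)=0$, we have $T_t(o)=0$. On the other hand, $T_t/t\to-\chi$ as $t\to0$, where $\chi=d(Z_1^\flat\wedge Z_2^\flat)$. The Killing identity gives, at $o$,
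$$\nabla^g_x\chi=2\big(R^g(x,Z_1)\wedge Z_2^\flat-R^g(x,Z_2)\wedge Z_1^\flat\big).$$
For a unit vector $x\perp Z_1,Z_2$, the value of this form on $(Z_1,Z_2,x)$ is $-2(\sec(x,Z_1)+\sec(x,Z_2))$. This is nonzero for some $x$, because the Ricci curvature is positive and $\sec(Z_1,Z_2)=0$. So $|T_t|$ is nonconstant for small $t\neq0$, and the geometry is not locally homogeneous.

For the four listed spaces, $\mathfrak h$ is the stabiliser of Cartan's cubic. We obtain a $\nabla^t$-parallel cubic $\Upsilon_t$. Since the torsion is skew, $(\nabla^{g_t}_X\Upsilon_t)(X,X,X)=0$. This is the definition of near integrability.

The tensor $\nabla^{g_t}\Upsilon_t$ vanishes at $o$. If $(g_t,\Upsilon_t)$ were locally homogeneous, it would vanish everywhere. Then $T_t$ would take values in $\Lambda^3V^*\cap(V^*\otimes\mathfrak h)$. By [Nu], this space is zero for $n=5,14,26$, and is spanned by the invariant 3-form $\phi$ for $n=8$. In the last case $T_t=f\phi$ with $\nabla^{g_t}\phi=0$. Then $df\wedge\phi=0$, so $f$ is constant, and $f(o)=0$. In every case $T_t\equiv0$, a contradiction. ∎

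*End of the proof of A(2).* It remains to realise $\mathfrak{sp}(m)\oplus\mathfrak u(1)$ on a complete manifold. Take Calabi's complete hyperkähler metric on $T^*\mathbb{CP}^m$, which has holonomy $Sp(m)$ [Ca].

Let $Z_1$ generate the fibre rotation. It preserves one complex structure $J$ and rotates the other two. So $\nabla^gZ_1\in cJ+\mathfrak{sp}(m)$ for a constant $c\ne0$. Let $Z_2$ generate a circle in the triholomorphic isometry group $SU(m+1)$, so that $\nabla^gZ_2\in\mathfrak{sp}(m)$. The two fields commute and are independent on a dense set.

By (8.1), the holonomy algebra of $\nabla^t$ lies in $\mathfrak{sp}(m)\oplus\mathbb RJ$. For small $t$ it projects onto $\mathfrak{sp}(m)$, so its derived algebra is $\mathfrak{sp}(m)$. The $J$-component of the curvature is $-tc\,d\zeta_2$. As $t\to0$, $d\zeta_2$ tends to $dZ_2^\flat$, which is nonzero because $Z_2$ is not parallel. So for small $t\ne0$ the holonomy algebra is $\mathfrak{sp}(m)\oplus\mathbb RJ$.

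Finally, $g$ is complete, so there is a smooth nonnegative proper function with bounded gradient. Average it over the torus generated by $Z_1,Z_2$. The gradient of the result lies in $\ker\beta$, so it has the same length for $g_t$ as for $g$. Hence $g_t$ is complete. ∎

## References

- [ABF] I. Agricola, J. Becker-Bender, T. Friedrich, *On the topology and the geometry of SO(3)-manifolds*, arXiv:1010.0260.
- [AFH] I. Agricola, T. Friedrich, J. Höll, *Sp(3) structures on 14-dimensional manifolds*, arXiv:1210.3056.
- [Be] M. Berger, Bull. Soc. Math. France 83 (1955), 279–330.
- [BN] M. Bobieński, P. Nurowski, *Irreducible SO(3) geometry in dimension five*, J. reine angew. Math. 605 (2007), 51–93.
- [Ca] E. Calabi, *Métriques kählériennes et fibrés holomorphes*, Ann. Sci. ENS 12 (1979).
- [CD] V. Cortés, L. David, *Generalized connections, spinors, and integrability of generalized structures on Courant algebroids*, arXiv:1905.01977.
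- [CF] S. Chiossi, A. Fino, *Nearly integrable SO(3) structures on 5-dimensional Lie groups*, J. Lie Theory 17 (2007), 539–562.
- [CG] G. Cavalcanti, M. Gualtieri, *Generalized complex geometry and T-duality*, arXiv:1106.1747.
- [CPR] G. Cavalcanti, J. Pedregal, R. Rubio, *Flat generalized connections on Courant algebroids*, arXiv:2503.21881.
- [CS] R. Cleyton, A. Swann, *Einstein metrics via intrinsic or parallel torsion*, Math. Z. 247 (2004).
- [Dy] E. Dynkin, *Semisimple subalgebras of semisimple Lie algebras*, Mat. Sbornik 30 (1952).
- [Ga] A. Galaev, *One component of the curvature tensor of a Lorentzian manifold*, arXiv:1001.4441.
- [GFS] M. Garcia-Fernandez, J. Streets, *Generalized Ricci Flow*, AMS, 2021.
- [GN] M. Godliński, P. Nurowski, *GL(2,R) geometry of ODE's*, J. Geom. Phys. 60 (2010).
- [HHO] F. Hassler, O. Hulík, D. Osten, *Current algebra and generalised Cartan geometry*, arXiv:2409.00176.
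- [Hi] N. Hitchin, *Brackets, forms and invariant functionals*, Asian J. Math. 10 (2006).
- [Jo] D. Joyce, *Compact Manifolds with Special Holonomy*, Oxford, 2000.
- [KT] C. Klimčík, A. Tseytlin, *Exact four-dimensional string solutions and Toda-like sigma models from null-gauged WZNW theories*, Nucl. Phys. B 424 (1994).
- [Le] T. Leistner, *On the classification of Lorentzian holonomy groups*, J. Differential Geom. 76 (2007).
- [LM] O. Lunin, J. Maldacena, *Deforming field theories with U(1)×U(1) global symmetry and their gravity duals*, JHEP 05 (2005), 033.
- [MS1] A. Moroianu, P. Schwahn, *Submersion constructions for geometries with parallel skew torsion*, arXiv:2409.14421.
- [MS2] A. Moroianu, P. Schwahn, *Geometries with parallel, skew-symmetric and closed torsion*, arXiv:2605.13227.
- [Na] P.-A. Nagy, *Prolongations of Lie algebras and applications*, arXiv:0712.1398.
- [Ni] L. Ni, *Hermitian connections and holonomy with parallel torsions*, arXiv:2611.28243.
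- [Nu] P. Nurowski, *Distinguished dimensions for special Riemannian geometries*, arXiv:math/0601020.
- [OR] C. Olmos, S. Reggiani, *The skew-torsion holonomy theorem and naturally reductive spaces*, J. reine angew. Math. 664 (2012).
- [OSW] T. Oliynyk, V. Suneeta, E. Woolgar, *A gradient flow for worldsheet nonlinear sigma models*, Nucl. Phys. B 739 (2006).
- [Re] S. Reggiani, *A Berger-type theorem for metric connections with skew-symmetric torsion*, arXiv:1111.5044.
- [Si] J. Simons, *On the transitivity of holonomy systems*, Ann. of Math. 76 (1962).
- [St] L. Stecker, *Reducible holonomy in closed torsion geometries*, arXiv:2602.01458.
- [Wo] J. Wolf, *The geometry and structure of isotropy irreducible homogeneous spaces*, Acta Math. 120 (1968); correction, 152 (1984).
- [WZ] M. Wang, W. Ziller, *Symmetric spaces and strongly isotropy irreducible spaces*, Math. Ann. 296 (1993), 285–326.
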